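\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[thm]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\ol}{\overline}
\newcommand{\db}{\partial_{\ol z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\II}{\mathrm{I\!I}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hess}{Hess}

\title[Sturm sequences and Loewner's conjecture]{Sturm sequences along arcs and the conjectures of Loewner and Carath\'{e}odory}
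\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Loewner's conjecture for analytic functions in every order: if $f$ is real analytic, then an isolated zero of $\partial^n f/\partial\ol z^n$ has index at most $n$. The proof allows variable coefficients, and so yields the affine and projective forms of Carath\'{e}odory's conjecture for analytic ovaloids. We also find the sharp bound for smooth functions: when $n\geq 2$, the largest index of a zero of finite order $m>n$ is $m-2$. In particular, the least order of an umbilic which violates Loewner's bound is $5$. We show that for Carath\'{e}odory's conjecture the least such order is $6$.
\end{abstract}

\maketitle

\section{Introduction}

Loewner's conjecture \cite{titus,gasull} states that if $f$ is a real function of $z=x+iy$ and $n\geq 1$, then every isolated zero of the vector field $\db^nf$ has index at most $n$. For $n=1$ this is the familiar bound for gradients. For $n=2$ it says that an isolated umbilic of a surface in $\R^3$ has index at most one, and so it implies Carath\'{e}odory's conjecture that closed convex surfaces have at least two umbilics. Both conjectures have recently been disproved in the smooth ($\mathcal{C}^\infty$) category, by examples which are flat at the singular point \cite{AU}. This leaves the analytic conjecture for $n\geq3$, and the question of what holds for smooth functions which are not flat. We settle both problems here.

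Let $V$ be a smooth complex valued function with an isolated zero at the origin $o$ of $\R^2$. Its \emph{index} $\ind(V)$ is its winding number along small circles about $o$, and its \emph{order} is the least degree in its Taylor series at $o$. We say that the zero is of \emph{\L ojasiewicz type} if $|V|\geq r^N$ near $o$ for some $N$, where $r:=|z|$. By \L ojasiewicz's inequality, all isolated zeros of real analytic functions are of this type.

\begin{thm}\label{thm:1}
Let $n\geq 1$, and let $f$ be a real valued analytic function such that $\db^nf$ has an isolated zero at $o$. Then
$$
\ind(\db^nf)\leq n.
$$
The same holds if $f$ is smooth and the zero is of \L ojasiewicz type.
\end{thm}

The operators which arise in geometry usually have variable coefficients, because the relevant conformal structure depends on the surface itself. We derive Theorem \ref{thm:1} from the following result, which covers such operators.

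\begin{thm}\label{thm:2}
Let $L$ be a linear differential operator of order $n$, with smooth complex coefficients, whose principal part at $o$ is $\db^n$. Let $f=O(r^{2n-1})$ be a smooth real function such that $Lf$ has a zero of \L ojasiewicz type at $o$. Then $\ind(Lf)\leq n$.
\end{thm}

The exponent $2n-1$ cannot be lowered (Note \ref{note:order}). To describe the applications, let $M\subset\R^3$ be a positively curved surface; if $M$ is closed, it is called an \emph{ovaloid}. A vector field $\xi$ transversal to $M$ is \emph{equiaffine} if $d\xi$ is tangent to $M$. The Euclidean normal, the affine normal of Blaschke, and the normals of relative (or Minkowski) geometry all have this property. The eigendirections of $d\xi$ are the \emph{principal directions} of $(M,\xi)$, and the points where $d\xi$ is a multiple of the identity are its \emph{umbilics}. In projective geometry the role of umbilics is taken by the \emph{quadratic points}, where $M$ has third order contact with a quadric. These are the singularities of the three Darboux directions of $M$.

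\begin{thm}\label{thm:3}
Let $M\subset\R^3$ be a positively curved analytic surface, and let $\xi$ be an analytic equiaffine field along $M$. Then the principal directions of $(M,\xi)$ have index at most $1$ at every isolated umbilic, and the Darboux directions of $M$ have index at most $1$ at every isolated quadratic point. In particular, every analytic ovaloid has at least two affine umbilics, and at least two quadratic points.
\end{thm}

Next we turn to smooth functions, without the \L ojasiewicz condition. An isolated zero of order $m$ of any smooth vector field has index at most $m$ (Lemma \ref{lem:trivial}). So Loewner's bound is in question only when $m>n$, and in this range it is replaced by the following one.

\begin{thm}\label{thm:4}
Let $m>n\geq 2$. If $f$ is a smooth real function and $\db^nf$ has an isolated zero of order $m$ at $o$, then
$$
\ind(\db^nf)\leq m-2.
$$
Equality holds for some $f$ whose Taylor series at $o$ is $y^{m+n}$.
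\end{thm}

Thus, for every $n\geq2$, the smooth Loewner conjecture holds for zeros of order at most $n+2$, and fails in each higher order. For surfaces, let the \emph{order} of a Euclidean umbilic be the order to which the trace-free second fundamental form vanishes there.

\begin{thm}\label{thm:5}
An isolated umbilic of finite order $m\geq3$ on a smooth surface in $\R^3$ has index at most $m/2-1$, and this value is attained for every such $m$. If a smooth closed convex surface has only one umbilic, then its order is at least $6$, and there is such a surface for which the order is exactly $6$.
\end{thm}

Theorem \ref{thm:2} is proved by counting sign changes in a Sturm sequence. The difficulty lies in the thin cusps, around arcs through $o$, where the leading form of $Lf$ gives no information. To enter these cusps we run Euclid's algorithm over a noncommutative ring of operators along the arcs (Section \ref{sec:euclid}). This produces an exact three term recurrence with the right signs at every scale, which we then follow along the Newton polygons of $Lf$ (Section \ref{sec:newton}). Theorem \ref{thm:3} is deduced in Section \ref{sec:geom}. The bounds in Theorems \ref{thm:4} and \ref{thm:5} come from a separate study of the complex roots of $\db^nf$ (Section \ref{sec:smooth}), and the examples which attain them are built in Section \ref{sec:ex}.

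For $n=2$, the analytic case of Theorem \ref{thm:1} is due to Hamburger \cite{hamburger}. It was revisited by Bol \cite{bol}, Klotz \cite{klotz}, Scherbel \cite{scherbel}, and Ivanov \cite{ivanov}, and was extended to umbilics of \L ojasiewicz type by Gutierrez, Mercuri, and S\'{a}nchez-Bringas \cite{GMS}. Titus \cite{titus} published an argument for analytic $f$ and all $n$. The early simplifications of Hamburger's work have been questioned, however (see \cite{scherbel,ivanov} and the account in \cite{GH}), and the analytic conjecture for general $n$ is listed as open by Gasull \cite[Problem 25]{gasull}. We use none of these results, but two of our basic tools come from this literature: the use of Sturm sequences to control winding numbers goes back to Loewner \cite{loewner} and Titus, and the descent along Puiseux expansions to the classical proofs for $n=2$. Index formulas for $\db^nf$ were found by Xavier \cite{xavier} and Broad \cite{broad}. Craizer and Garcia discussed the equiaffine conjecture in \cite{CG3}, and obtained the bounds of Theorem \ref{thm:3} under additional nondegeneracy assumptions \cite{CG1,CG2}; see also \cite{OT} for quadratic points. In lower regularity, Ghomi and Howard \cite{GH} recast Carath\'{e}odory's conjecture as a problem on asymptotically constant graphs, and found convex surfaces with no umbilics away from one singular point, while Ando, Fujiyama, and Umehara \cite{AFU} found $\mathcal{C}^1$ umbilics of arbitrarily high index. The flat smooth counterexamples for $n=2$ were announced by Alp\"{o}ge, who credits J.-P. Smith, and were simplified by Ando and Umehara \cite{AU}. We borrow a periodic function from \cite{AU} to close up the surface in Theorem \ref{thm:5}.

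\section{Euclid's Algorithm Along Arcs}\label{sec:euclid}

Let $L$ and $f$ be as in Theorem \ref{thm:2}. In polar coordinates set $E:=r\partial_r$ and $\partial:=\partial_\theta$. Since $z\partial_z=(E-i\partial)/2$, we have
$$
(2iz)^n\partial_z^n=\ell(E,\partial),\qquad\text{where}\qquad \ell(\lambda,\xi):=\prod_{j=0}^{n-1}\big(\xi+i(\lambda-2j)\big).
$$
As $f$ is real, it follows that
$$
W:=(2iz)^n\,\ol{Lf}=\Lambda f,\qquad \Lambda=\sum_{j+k\leq n}c_{jk}(r,\theta)E^j\partial^k,
$$
where the coefficients $c_{jk}$ are smooth up to $r=0$, and for $r=0$ they are the constant coefficients of $\ell$. The winding number of $W$ along small circles is $\wind(W)=n-\ind(Lf)$. So our task is to show that $\wind(W)\geq0$.

Since $Lf$ is not flat, $f=r^d\phi(\theta)+O(r^{d+1})$, where $d\geq 2n-1$ and $\phi$ is a nonzero trigonometric polynomial. If $\phi$ is constant, then $W/r^d$ tends to the nonzero constant $\ell(d,0)\phi$, and we are done. Hence \emph{we assume that $\phi$ is not constant}.

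We begin with the classical Sturm sequence of $\ell$.

\begin{lem}\label{lem:model}
Fix $\lambda\geq 2n-1$, and write $\ell(\lambda,\xi)=b(\xi)+ia(\xi)$ with $a$, $b$ real. Let $0\leq j\leq n-1$ and $k:=n-1-j$. Then the coefficients of $\xi^k,\dots,\xi^{n-1+j}$ in the $2j+1$ polynomials
\begin{equation}\label{eq:list}
a,\ b,\ \xi a,\ \xi b,\ \dots,\ \xi^{j-1}a,\ \xi^{j-1}b,\ \xi^ja
\end{equation}
form an invertible matrix. In the unique combination $q_k$ of these polynomials which is monic of degree $k$, the coefficient of $\xi^ja$ is positive. The polynomials $q_0,\dots,q_{n-1}$ and $q_n:=b$ have only real zeros.
\end{lem}
\begin{proof}
The zeros of $\ell(\lambda,\cdot)$ lie in the open lower half plane, so its argument decreases strictly from $n\pi$ to $0$ along $\R$. Hence $b$ and $a$, which have degrees $n$ and $n-1$, have simple real zeros which strictly interlace. Further, $q_n=b$ is monic, and $a$ is a positive multiple of a monic polynomial $q_{n-1}$. Suppose that $q_{k+1}$ and $q_k$ are monic of degrees $k+1$ and $k\geq1$, with strictly interlacing real zeros. The remainder of $q_{k+1}$ modulo $q_k$ alternates in sign at the zeros of $q_k$, and is negative at the largest one. Thus
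$$
q_{k+1}=(\xi-c_k)q_k-\beta_kq_{k-1},\qquad \beta_k>0,
$$
where $q_{k-1}$ is monic of degree $k-1$, and its zeros strictly interlace those of $q_k$. By descending induction, $q_k$ is a combination of \eqref{eq:list} in which $\xi^ja$ has positive coefficient. Moreover, the span of \eqref{eq:list} contains $q_k,\dots,q_{n-1},b,\dots,\xi^{j-1}b$, which are monic of degrees $k,\dots,n-1+j$. So the matrix is invertible.
\end{proof}

A \emph{center} is a finite sum $\gamma(r)=\theta_0+\sum s_jr^{\alpha_j}$, with real coefficients and positive rational exponents. We will study $W$ along the arcs $\theta=\gamma(r)+sr^\alpha$. To this end set $u:=\theta-\gamma(r)$, and expand all smooth functions of $(r,\theta)$ as formal series in the \emph{monomials} $r^\rho u^p$. Here $p\geq0$ is an integer, $\rho\geq0$ is rational, and the exponents $\rho$ in any one series are required to have a common denominator. On these series $\partial=\partial_u$. Differentiation along the arcs corresponds to
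$$
D:=r\partial_r+\alpha u\partial_u,\qquad D(r^\rho u^p)=(\rho+p\alpha)\,r^\rho u^p,
$$
where $\partial_r$ is now taken with $u$ fixed. We call $\rho+p\alpha$ the \emph{$\alpha$-weight} of $r^\rho u^p$, and for the moment treat $\alpha$ as a variable. Note that
\begin{equation}\label{eq:E}
E=D-v\partial,\qquad v:=r\gamma'(r)+\alpha u.
\end{equation}

Let $\cK$ be the ring of real rational functions $t(\lambda,\alpha)$ whose denominators have no zeros for $\lambda\geq2n-1$, $\alpha\geq0$. Let $\cR$ be the ring of formal sums
$$
T=\sum r^\rho u^p\,t_{\rho,p}(D,\alpha),\qquad t_{\rho,p}\in\cK,
$$
which are multiplied by the rule $t(D,\alpha)\,r^\rho u^p=r^\rho u^p\,t(D+\rho+p\alpha,\alpha)$. This ring acts on the space $\cM$ of series $\sum c_{\rho,p}(\alpha)r^\rho u^p$ with $\rho\geq 2n-1$, whose coefficients are rational functions without poles for $\alpha\geq0$. By hypothesis, the series of $f$ lies in $\cM$.

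We call $t_{0,0}$ the \emph{symbol} of $T$, and say that $T$ is \emph{positive} if its symbol is positive for all $\lambda\geq 2n-1$, $\alpha\geq 0$. The symbol is a ring homomorphism $\cR\to\cK$. A square matrix over $\cR$ whose symbol is invertible over $\cK$ is itself invertible, by the geometric series. Finally,
$$
\partial T=T^+\partial+T_u,
$$
where $T^+$ is obtained from $T$ by replacing $D$ with $D+\alpha$, and $T_u$ by differentiating the monomials of $T$ with respect to $u$. With this rule, the polynomials $\sum T_k\partial^k$ form a ring $\cR[\partial]$, which also acts on $\cM$. Their degrees and coefficients always refer to this form, with $\partial$ on the right.

\begin{prop}\label{prop:sturm}
To each center $\gamma$ one may assign series $h_0,\dots,h_n\in\cM$ with the following properties.
\begin{enumerate}
\item[(i)] $h_0=f$, $h_{n-1}=T\Im(W/\sigma)$, and $h_n=\Re(W/\sigma)$, where $T\in\cR$ is positive and $\sigma$ is a complex series with constant term $1$.
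\item[(ii)] With $h_{-1}:=0$, there are $C_k$, $S_k\in\cR$, with $S_k$ positive, such that
$$
\partial h_k=h_{k+1}+C_kh_k+S_kh_{k-1},\qquad 0\leq k<n.
$$
\item[(iii)] The terms of $h_k$ which do not contain $u$ are independent of $\alpha$.
\item[(iv)] If $\alpha$ is given a positive rational value, and $s\in\R$, then replacing $\gamma$ with $\gamma+sr^\alpha$ replaces $h_k(r,u)$ with $h_k(r,u+sr^\alpha)$.
\item[(v)] If $\gamma=\theta_0$ is constant and $\alpha=0$, then, up to higher powers of $r$, $h_k$ is the expansion of $r^d\,(q_k(\partial)\phi)(\theta_0+u)$, where $q_k$ is taken at $\lambda=d$.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{(I)} Using \eqref{eq:E}, we regard $\partial^j\Lambda$ as an element of the complexification of $\cR[\partial]$. Since $E$ commutes with $\partial$, its powers may be computed by expanding the powers of $D-v\xi$, where $\xi$ is a commuting variable, writing $\xi$ on the right, and then replacing $\xi$ with $\partial$. So $\partial^j\Lambda$ has degree $n+j$, and its leading coefficient is the series
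$$
\sigma:=\sum_{k=0}^n c_{k,n-k}(-v)^k.
$$
As $v$ has no constant term, $\sigma$ has constant term $1$, and the symbols of the coefficients of $\partial^j\Lambda$ are the coefficients of $\xi^j\ell(\lambda,\xi)$. Write
$$
\sigma^{-1}\partial^j\Lambda=B_j+iA_j,\qquad A_j,\ B_j\in\cR[\partial].
$$
Then $B_j$ is monic of degree $n+j$, and $A_j$ has degree $n-1+j$. On passing to symbols, they become $\xi^jb$ and $\xi^ja$ respectively.

For $0\leq j\leq n-1$, let $\cN_j$ be the left $\cR$-module spanned by
\begin{equation}\label{eq:basis}
A_0,\ B_0,\ \dots,\ A_{j-1},\ B_{j-1},\ A_j,
\end{equation}
and set $k:=n-1-j$. By Lemma \ref{lem:model}, the coefficients of $\partial^k,\dots,\partial^{n-1+j}$ in these elements form an invertible matrix over $\cR$. Consequently \eqref{eq:basis} is a basis of $\cN_j$, no nonzero element of $\cN_j$ has degree less than $k$, and $\cN_j$ contains a unique monic element $P_k$ of degree $k$. On passing to symbols, $P_k$ becomes $q_k$. In particular, the coordinate $T_k\in\cR$ of $P_k$ with respect to $A_j$ is positive. We set
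$$
P_n:=B_0,\qquad h_k:=P_kf.
$$
Then (i) holds, because $P_0=1$ and $P_{n-1}=T_{n-1}A_0$.

\textbf{(II)} Since
$$
\partial(B_j+iA_j)=B_{j+1}+iA_{j+1}-\frac{\sigma_u}{\sigma}(B_j+iA_j),
$$
we have $\partial\cN_j\subset\cN_{j+1}$. Let $1\leq k\leq n-1$ and $j=n-1-k$. Then $\partial P_k-P_{k+1}$ lies in $\cN_{j+1}$ and has degree at most $k$. Subtracting suitable left multiples of $P_k$ and $P_{k-1}$, we obtain an element of $\cN_{j+1}$ of degree less than $k-1$, which must vanish. Thus
$$
\partial P_k=P_{k+1}+C_kP_k+S_kP_{k-1}.
$$
Comparing the coordinates of both sides with respect to $A_{j+1}$ gives
$$
T_k^+=S_kT_{k-1}.
$$
So $S_k$ is positive. This proves (ii) for $k\geq1$. For $k=0$ it holds, with $S_0:=1$, because $P_1$ is monic of degree one.

\textbf{(III)} The operators $P_k$ were obtained by inverting matrices, and this commutes with ring homomorphisms. The remaining properties follow from this observation. Setting $u=0$ is a homomorphism of $\cR$, after which $\alpha$ appears neither in $v$ nor in the multiplication rule. So it disappears from the coefficients of $A_j$, $B_j$, and $P_k$, which gives (iii). If $\alpha>0$ is a fixed rational number, then the substitution $u\mapsto u+sr^\alpha$ commutes with $D$ and $\partial$. It carries $v$ and the expansions of smooth functions for the center $\gamma$ to those for $\gamma+sr^\alpha$, which gives (iv). Finally, if $\gamma$ is constant and $\alpha=0$, then $v=0$, and $A_j$, $B_j$ agree with their symbols modulo $r$. So the same is true of $P_k$, which gives (v).
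\end{proof}

\section{Newton Polygons and Sign Changes:\\ Proofs of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:newton}

Now we give $\alpha$ a real value. We allow any $\alpha>0$, and also $\alpha=0$ when $\gamma$ is constant. Substitute $u=sr^\alpha$ in the series $W$ and $h_k$, and let $G(s)$ and $H_k(s)$ be the coefficients of the lowest power of $r$ which occurs in each of them. If $h_k$ vanishes for this value of $\alpha$, set $H_k:=1$. For $\alpha>0$, these functions are nonzero polynomials. For $\alpha=0$, they are translates of the trigonometric polynomials $\ell(d,\partial)\phi$ and $q_k(\partial)\phi$, by (v). These are nonzero as well, since $\phi$ is not constant and the $q_k$ have only real zeros. Here and below, (i)--(v) refer to Proposition \ref{prop:sturm}. By (i),
\begin{equation}\label{eq:top}
\begin{aligned}
&H_n=\Re G, &&\text{if } \Re G\not\equiv0,\\
&H_{n-1}\text{ is a positive multiple of }\Im G,\quad &&\text{if } \Im G\not\equiv0.
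\end{aligned}
\end{equation}

Fix a continuous branch of $\arg W$ for small $r>0$ and $\theta\in\R$. On the set where $G\neq0$, the limit
$$
\Theta(s):=\lim_{r\to0}\arg W\big(r,\gamma(r)+sr^\alpha\big)
$$
exists, and is a continuous argument of $G$. If $s$ is not a zero of $G$ or of any $H_k$, let $\epsilon_k:=\sgn H_k(s)$. By \eqref{eq:top}, the number $\epsilon_n+i\epsilon_{n-1}$ has an argument $\omega$ with $|\omega-\Theta(s)|\leq\pi/4$. Writing $\var$ for the number of sign changes in a sequence, we define
$$
\Phi(s):=\Big\lfloor\frac{\omega}{\pi}\Big\rfloor-\var(\epsilon_0,\dots,\epsilon_{n-1})
=\Big\lfloor\frac{\omega}{\pi}+\frac12\Big\rfloor-\var(\epsilon_0,\dots,\epsilon_{n}).
$$
This is a step function of $s$, with finitely many steps when $\alpha>0$. We write $\Phi_{\gamma,\alpha}$, $\Theta_{\gamma,\alpha}$, $G_{\gamma,\alpha}$ when the dependence on $\gamma$ and $\alpha$ matters. Note that
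\begin{equation}\label{eq:period}
\Phi_{0,0}(s+2\pi)=\Phi_{0,0}(s)+2\wind(W).
\end{equation}
Further, by (iv) and (v),
\begin{equation}\label{eq:shift}
\Phi_{\gamma+s_0r^\alpha,\alpha}(s)=\Phi_{\gamma,\alpha}(s_0+s)\qquad\text{for rational }\alpha.
\end{equation}
We will show that $\Phi_{0,0}$ is nondecreasing.

For a complex number $g\neq0$, let $\nu(g):=n$ if $\Re g\neq0$, and $\nu(g):=n-1$ otherwise. By one or the other of the two formulas for $\Phi$, as long as $\Theta$ stays close to a fixed argument of $g$, we have
\begin{equation}\label{eq:local}
\Phi=const.-\var(\epsilon_0,\dots,\epsilon_{\nu(g)}).
\end{equation}

We also need two ways of ordering the monomials. In the \emph{ordering $\alpha+$}, one monomial \emph{dominates} another if it has smaller $\alpha$-weight, or the same $\alpha$-weight and a lower power of $u$. The \emph{ordering $\alpha-$} is defined similarly for $\alpha>0$, with ties decided in favor of the higher power of $u$. In either ordering every nonzero series has a \emph{leading term}; we regard the zero series as dominated by every other. For a fixed value of $\alpha$, the leading term of $h_k$ in the ordering $\alpha+$ gives the lowest order term of $H_k$ at $s=0$, and that in the ordering $\alpha-$ gives the highest order term of $H_k$. A positive operator multiplies the leading term of a series by a positive factor, and no element of $\cR$ can produce a monomial which dominates the leading one. So (ii) yields that, for $k<n$,
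\begin{equation}\label{eq:lead}
\begin{gathered}
\text{if $h_k$ has leading term $c\,r^\rho u^p$ with $p\geq1$, then}\\
\text{$h_{k+1}+S_kh_{k-1}$ has leading term $pc\,r^\rho u^{p-1}$.}
\end{gathered}
\end{equation}
This holds whether the $\alpha$ in the coefficients is given a value or kept as a variable.

\begin{lem}\label{lem:vertex}
If $G(0)\neq0$, then $\Phi(0-)\leq\Phi(0+)$.
\end{lem}
\begin{proof}
Let $\nu:=\nu(G(0))$. By \eqref{eq:local}, we must show that $\var(\epsilon_0,\dots,\epsilon_\nu)$ does not increase as $s$ passes through $0$. For the given value of $\alpha$, let $c_k\mu_k$ be the leading term of $h_k$ in the ordering $\alpha+$, and let $p_k$ be the exponent of $u$ in the monomial $\mu_k$. If $h_k=0$, set $c_k:=1$ and $p_k:=0$. Then $\epsilon_k=\sgn(c_ks^{p_k})$ near $s=0$. Thus a pair of adjacent indices affects the count only if, for one of them, say $k$, the exponent $p_k$ is odd, while for the other, say $j$, it is even. Such a pair loses a sign change if $c_jc_k>0$, and gains one otherwise.

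So it suffices to fix $k\leq\nu$ with $p_k$ odd, and check that the pairs which contain $k$ produce no net gain. By \eqref{eq:top}, $p_\nu=0$. Hence $k<\nu$, and \eqref{eq:lead} applies. If one of $h_{k\pm1}$, say $h_j$, dominates the other, then $\mu_j=\mu_k/u$ and $c_jc_k>0$. So the pair $\{j,k\}$ loses a sign change. Otherwise $\mu_{k+1}=\mu_{k-1}$, and $c_{k+1}+\beta c_{k-1}$ equals $0$ or $p_kc_k$, for some $\beta>0$. Then at least one of $c_{k\pm1}$ has the sign of $c_k$. Since $p_{k+1}=p_{k-1}$, either neither pair affects the count, or one of them loses a sign change. In no case is there a net gain.
\end{proof}

Next we vary $\alpha$. Here one has to take care, since the coefficients of $h_k$ depend on $\alpha$ and may change sign. The recurrence shows that $\Phi$ is not affected when they do.

\begin{lem}\label{lem:edge}
Fix a center $\gamma$ and an allowed value $\alpha_0$. If $\alpha>\alpha_0$ is sufficiently close to $\alpha_0$, then
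$$
\Phi_{\gamma,\alpha}(s)=\Phi_{\gamma,\alpha_0}(0\pm)\qquad\text{for all }\pm s>0.
$$
If $\alpha_0>0$, and $\alpha<\alpha_0$ is sufficiently close to $\alpha_0$, then
$$
\Phi_{\gamma,\alpha}(s)=\Phi_{\gamma,\alpha_0}(\pm\infty)\qquad\text{for all }\pm s>0.
$$
\end{lem}
\begin{proof}
We use the ordering $\alpha_0+$ in the first case, and $\alpha_0-$ in the second. Let $s_0$ have the same sign as $s$, with $|s_0|$ small in the first case and large in the second. We have to show that $\Phi_{\gamma,\alpha}(s)=\Phi_{\gamma,\alpha_0}(s_0)$.

Keeping $\alpha$ as a variable in the coefficients, let $g\mu$ be the leading term of $W$, and $c_k(\alpha)\mu_k$ that of $h_k$, whenever $h_k\neq0$. The number $g$ does not depend on $\alpha$. Since a Newton polygon has only finitely many vertices, for $\alpha$ close to $\alpha_0$ on the given side each of these monomials is the only one of least $\alpha$-weight in its series. Further, the rational function $c_k$ has no zeros there. So the functions $G$ and $H_k$ for $(\gamma,\alpha)$ are the monomials in $s$ given by these terms.

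\textbf{(I)} First we compare the arguments. Consider the region between the arcs $u=sr^\alpha$ and $u=s_0r^{\alpha_0}$. If $\mu'\neq\mu$ is a monomial of $W$, then $|\mu'/\mu|$ is monotone in $|u|$. As $r\to0$, this ratio tends to $0$ on the first arc. It does so on the second arc as well, except for the finitely many $\mu'$ with the same $\alpha_0$-weight as $\mu$, for which it is a power of $|s_0|$ that is as small as we please. If $\alpha_0>0$, Taylor's theorem now shows that $W/(g\mu)$ is close to $1$ throughout the region, for small $r$. If $\alpha_0=0$, then $\mu=r^du^p$ and
$$
W/r^d=gu^p+O(|u|^{p+1})+O(r),
$$
which gives the same conclusion when $p\alpha<1$. So $\Theta_{\gamma,\alpha_0}(s_0)$ is close to $\Theta_{\gamma,\alpha}(s)$, which is an argument of $\pm g$. By \eqref{eq:local}, it remains to compare $\var(\epsilon_0,\dots,\epsilon_\nu)$ on the two arcs, where $\nu:=\nu(g)$.

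\textbf{(II)} Call an index $k$ \emph{resonant} if $h_k\neq0$ and $c_k(\alpha_0)=0$. If $k$ is not resonant, then $\epsilon_k$ is the same on both arcs. By (i), neither $0$ nor $\nu$ is resonant. So it is enough to prove the following claim: \emph{if $k<n$ is resonant, then $k\pm1$ are not resonant, and $\epsilon_{k+1}=-\epsilon_{k-1}$.} Indeed, the value of $\epsilon_k$ then has no effect on the number of sign changes.

Suppose that the claim fails, and among the indices for which it fails choose $k$ with $\mu_k$ most dominant. By (iii), $\mu_k$ contains $u$, so \eqref{eq:lead} applies. If one of $h_{k\pm1}$, say $h_j$, dominates the other, then $\mu_j=\mu_k/u$ and $c_j(\alpha_0)=0$. Otherwise $\mu_{k+1}=\mu_{k-1}$, this monomial equals or dominates $\mu_k/u$, and
$$
c_{k+1}(\alpha_0)+\beta c_{k-1}(\alpha_0)=0
$$
for some $\beta>0$. Since the claim fails for $k$, both of these terms must vanish. So in either case $k$ has a resonant neighbor $j$ such that $\mu_j$ dominates $\mu_k$. We cannot have $j=n$, because one of $n-1$ and $n$ is $\nu$. Hence $j<n$, and the claim fails for $j$ too, since its neighbor $k$ is resonant. This contradicts the choice of $k$.
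\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Say that $\Phi$ \emph{drops} at $s$ if $\Phi(s-)>\Phi(s+)$. By \eqref{eq:period}, it suffices to show that $\Phi_{0,0}$ never drops. Suppose that it drops at $\theta_0$, and set $\gamma_0:=\theta_0$, $\alpha_0:=0$. We construct rational numbers $\alpha_0<\alpha_1<\cdots$ and centers
$$
\gamma_{j+1}=\gamma_j+s_{j+1}r^{\alpha_{j+1}},\qquad s_{j+1}\neq0,
$$
such that each $\Phi_{\gamma_j,\alpha_j}$ drops at $0$. For $j=0$ this holds by \eqref{eq:shift}.

Given $\gamma_j$ and $\alpha_j$, write $\Phi_\alpha:=\Phi_{\gamma_j,\alpha}$. Assume that none of the functions $\Phi_\alpha$ with $\alpha>\alpha_j$ drops at any $s\neq0$. Then $\Phi_\alpha(0+)\leq\Phi_\alpha(+\infty)$ and $\Phi_\alpha(-\infty)\leq\Phi_\alpha(0-)$ for these $\alpha$. So, by Lemma \ref{lem:edge}, $\Phi_\alpha(0+)$ is a nonincreasing, and $\Phi_\alpha(0-)$ a nondecreasing, function of $\alpha\geq\alpha_j$. Hence every $\Phi_\alpha$ drops at $0$. On the other hand, the series of $W(r,\gamma_j(r))$ is nonzero by the \L ojasiewicz condition, so $G_{\gamma_j,\alpha}$ is a nonzero constant for large $\alpha$. This contradicts Lemma \ref{lem:vertex}.

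Thus $\Phi_{\alpha_{j+1}}$ drops at $s_{j+1}$, for some $\alpha_{j+1}>\alpha_j$ and $s_{j+1}\neq0$. The number $\alpha_{j+1}$ is rational, since for irrational $\alpha$ the functions $G$ and $H_k$ are monomials, and $\Phi_\alpha$ is constant on each side of $0$. Now \eqref{eq:shift} completes the construction.

By Lemma \ref{lem:vertex}, $G_{\gamma_j,\alpha_j}(0)=0$ for all $j$. By the formal Weierstrass preparation theorem and the Newton--Puiseux theorem,
$$
W(r,\theta_0+u)=r^d\,U(r,u)\prod_{k}\big(u-\zeta_k(r)\big)
$$
as formal series, where $U(0,0)\neq0$, and the $\zeta_k$ are finitely many complex Puiseux series without constant term. For $j\geq1$, the condition $G_{\gamma_j,\alpha_j}(0)=0$ means that, for some $k$, all exponents in $\gamma_j-\theta_0-\zeta_k$ exceed $\alpha_j$. One value of $k$ serves for infinitely many $j$. Then all $\alpha_j$ with $j\geq1$ occur as exponents in $\zeta_k$, so they have a common denominator, and $\alpha_j\to\infty$. But $W(r,\gamma_j(r))=O(r^{\alpha_j})$ by the same factorization, which violates the \L ojasiewicz condition for large $j$.
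\end{proof}

To obtain Theorem \ref{thm:1}, we dispose of the zeros of low order by a standard observation.

\begin{lem}\label{lem:trivial}
If a smooth function $V$ has an isolated zero of order $m$ at $o$, then $\ind(V)\leq m$.
\end{lem}
\begin{proof}
After rotating the domain and the range, we may assume that $\partial_y^m\Re V(o)\neq0$. Take a small rectangle centered at $o$, whose width is sufficiently small relative to its height. Then $\Re V$ has no zeros on the horizontal sides, and by Rolle's theorem at most $m$ zeros on each vertical side. Each full turn of $V$ requires two such zeros.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By Lemma \ref{lem:trivial}, we may assume that $\db^nf$ has order greater than $n$. Then $\db^n$ annihilates the Taylor polynomial of $f$ of degree $2n-2$. We subtract this polynomial from $f$ and apply Theorem \ref{thm:2}.
\end{proof}

\begin{note}\label{note:order}
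Theorem \ref{thm:2} fails for functions of order $2n-2$. For $n\geq2$, take $f=|z|^{2n-2}$ and $L=\db^n+z^k\partial_z\db^{n-1}$. Then $Lf$ is a nonzero multiple of $z^{k+n-2}$, for any $k\geq1$. For $n=1$, take $f=1$ and $L=\db+z^k$. See \cite{ES} for a related phenomenon in CR geometry.
\end{note}

\begin{note}
The first formula for $\Phi$ shows that $(-1)^\Phi=\epsilon_0$. Since $\Phi_{0,0}$ is nondecreasing, it increases whenever $\phi$ changes sign. So if the leading form of $f$ changes sign $2k$ times around $o$, then the bound in Theorem \ref{thm:2} improves to $n-k$.
\end{note}

\section{Support Functions and Osculating Quadrics:\\ Proof of Theorem \ref{thm:3}}\label{sec:geom}

Let $F$ be a real analytic function with definite Hessian. After an orientation preserving linear change of $(x,y)$, we may assume that $\Hess F(o)$ is a multiple of the identity. By the implicit function theorem, there is then an analytic complex vector field $Z$ near $o$ with
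$$
\Hess F(Z,Z)=0,\qquad Z(o)=\db.
$$
We call $Z$ a \emph{null field} of $F$. If $d^nf$ denotes the symmetric $n$-linear form of $n$th derivatives of $f$, then
$$
L_nf:=d^nf(Z,\dots,Z)
$$
is an operator of the kind considered in Theorem \ref{thm:2}. It remains to find, in each of the two geometries, a function $f$ which vanishes to the required order.

\begin{proof}[Proof of Theorem \ref{thm:3}]
\textbf{(I)} Let $p$ be an isolated umbilic of $(M,\xi)$. Since $M$ is positively curved, after a rotation we may parametrize it near $p=X(o)$ by an analytic map $X(x,y)$ with normal vector $N=(x,y,1)$. Set $F:=\langle X,N\rangle$ and $K:=\langle\xi,N\rangle$. As $dX$ and $d\xi$ are orthogonal to $N$, the first two components of $X$ and $\xi$ are $\nabla F$ and $\nabla K$ respectively. So if $d\xi=dX\circ S$, then
$$
\Hess K=(\Hess F)\,S,
$$
and $\Hess F$ is definite. Let $Z$ be a null field of $F$. Then $\Re Z$ and $\Im Z$ are orthogonal and of equal length with respect to $\pm\Hess F$. In this frame $S$ is symmetric, and $L_2K$ is a nonvanishing real multiple of $S_{11}-S_{22}+2iS_{12}$. Thus $L_2K$ has an isolated zero at $o$, whose index is twice that of the principal directions.

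Let $c$ be the eigenvalue of $S$ at $o$, and let $f$ be the function $K-cF$ minus its Taylor polynomial of degree one. Then $f=O(r^3)$ and $L_2f=L_2K$. By Theorem \ref{thm:2}, the principal directions have index at most $1$. If $M$ is an ovaloid with finitely many umbilics, then their indices add up to $2$, so there are at least two of them.

\textbf{(II)} Next write $M$, near any point $p$, as a graph $X=(x,y,F(x,y))$ over its tangent plane. After a reflection of the third coordinate $w$ if necessary, and a linear change of $(x,y)$, we have $F=|z|^2+O(r^3)$. Let $Z$ be a null field of $F$, and set $C:=L_3F$. The quadratic points are the zeros of the trace-free part of $d^3F$ with respect to $\Hess F$, and the Darboux directions are the null directions of this cubic form, see \cite{CG1}. So the quadratic points are the zeros of $C$, and the Darboux directions have index $\ind(C)/3$.

Suppose that $p$ is an isolated quadratic point. We need to show that $\ind(C)\leq3$, and by Lemma \ref{lem:trivial} we may assume that $C=O(r^2)$. Since $d^2X(Z,Z)=0$, the chain rule gives
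\begin{equation}\label{eq:quadric}
L_3(Q\circ X)=(Q_w\circ X)\,C
\end{equation}
for every polynomial $Q(x,y,w)$ of degree two. As $C(o)=0$, the cubic part of $F$ is $|z|^2l$ for a real linear form $l$. Thus $Q_0:=w-|z|^2-wl$ satisfies $Q_0\circ X=O(r^4)$. By \eqref{eq:quadric}, the quartic part of $Q_0\circ X$ is annihilated by $\db^3$. Being real, it equals $c|z|^4$ for some $c\in\R$. Now set
$$
Q:=Q_0-cw^2,\qquad f:=Q\circ X.
$$
Then $f=O(r^5)$, and $Q_w=1$ at $p$. So $\ind(C)=\ind(L_3f)\leq3$, by \eqref{eq:quadric} and Theorem \ref{thm:2}.

Finally let $M$ be an ovaloid, with the complex structure given by its second fundamental form $\II$. In a graph chart, $\II$ and the Christoffel symbols of the induced metric are multiples of $\Hess F$, so they vanish on $(Z,Z)$. Hence $C$ is a nonvanishing multiple of $(\nabla\II)(Z,Z,Z)$. The latter defines a global section of the third power of the dual of $T^{0,1}M$, which has Euler number $3\chi(M)=6$. As isolated zeros of this section have index at most $3$, it has at least two zeros.
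\end{proof}

\section{Complex Roots of Smooth Functions:\\ The Bounds in Theorems \ref{thm:4} and \ref{thm:5}}\label{sec:smooth}

In the rest of the paper we use Cartesian coordinates, and set
$$
W:=(\partial_y+i\partial_x)^nf=(2i)^n\,\ol{\db^nf}.
$$
Thus $\ind(\db^nf)=-\ind(W)$. Since $(\partial_y-i\partial_x)^nW=\Delta^nf$ is real,
\begin{equation}\label{eq:compat}
\Im\big((\partial_y-i\partial_x)^nW\big)=0.
\end{equation}
Suppose that $W$ has order $m>n$, and let $W_m$ be its leading form. Rotate the coordinates so that $W_m(0,1)\neq0$. If $W_m$ is a multiple of a power of a real linear form, we arrange that this form is $y$. By the Malgrange preparation theorem \cite[Thm.~7.5.5]{hormander}, near $o$ we have
$$
W=U(x,y)\prod_{j=1}^m\big(y-\zeta_j(x)\big),
$$
where $U$ is smooth, $U(o)\neq0$, and the product is a polynomial in $y$ whose coefficients are smooth complex functions of $x$. As $x\to0$, the unordered family $\zeta_j(x)/x$ tends to the zeros of $W_m(1,\cdot)$.

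\begin{lem}\label{lem:roots}
It is impossible that $\Im\zeta_j(x)<0$ for all $j$ and all small $x>0$.
\end{lem}
\begin{proof}
Suppose otherwise.

\textbf{(I)} First we show that $W_m$ is a real multiple of $y^m$. The zeros of $W_m(1,\cdot)$ lie in the closed lower half plane. By the Gauss--Lucas theorem, so do the $n+1$ zeros $t_j$ of $R(1,\cdot)$, where $R:=\partial_y^{m-n-1}W_m$. Since $2(y-tx)=(i-t)\ol z-(i+t)z$, we may write
$$
R=c\prod_{j=1}^{n+1}(\ol z-a_jz),\qquad a_j:=\frac{i+t_j}{i-t_j},\qquad |a_j|\leq1,\qquad c\neq0.
$$
On the other hand, $R=(2i)^n\partial_z^ng$ for a real form $g$ of degree $2n+1$. The coefficients of $z^{n+1}\ol z^n$ and $z^n\ol z^{n+1}$ in $g$ are conjugate. So the coefficient of $z\ol z^n$ in $R$ has $n+1$ times the modulus of that of $\ol z^{n+1}$, that is, $|\sum a_j|=n+1$. Hence the $a_j$ are equal and of modulus one, and $R(1,\cdot)$ has a real zero of multiplicity $n+1$.

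Now if all zeros of a polynomial $P$ lie in the closed lower half plane, then every multiple real zero $t$ of $P'$ is a zero of $P$. Otherwise $\Im(P'/P)(t)=0$ would force all zeros of $P$ to be real, and then $(P'/P)'(t)<0$, a contradiction. Applying this repeatedly, we find that $W_m(1,\cdot)$ has a real zero of multiplicity $m$. So $W_m$ is a multiple of $y^m$ by our choice of coordinates, and the factor is real by \eqref{eq:compat}. Dividing $f$ by this factor, we have $U(o)=1$ and $\zeta_j(x)=o(x)$.

\textbf{(II)} The function $\gamma:=\frac1m\sum\Re\zeta_j$ is smooth, and $\gamma'(0)=0$. Set $u:=y-\gamma(x)$, and write $\zeta_j-\gamma=x_j+iy_j$, and
$$
\prod_{j=1}^m(y-\zeta_j)=u^m+e_1u^{m-1}+\dots+e_m.
$$
Since $\sum x_j=0$, and $y_j<0$ for $x>0$, we have there
$$
e_1=i\eta,\quad\eta:=-\sum_j y_j>0,\qquad q:=-\Re e_2=\frac12\sum_j x_j^2+\sum_{j<k}y_jy_k>0.
$$
Let $\rho:=\sqrt{2q+\eta^2}$. Then $\rho^2$ is smooth, $\rho=o(x)$, and $|\zeta_j-\gamma|\leq\rho$. Thus $e_j=O(\rho^j)$, and the smooth functions $w_j(x):=(\partial_y^{m-j}W)(x,\gamma(x))$ satisfy
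\begin{equation}\label{eq:wj}
w_j=(m-j)!\,U(x,\gamma(x))\,e_j+O(\rho^{j+1})=O(\rho^j).
\end{equation}

In the coordinates $(x,u)$, the operator $\partial_y-i\partial_x$ becomes $\kappa\partial_u-i\partial_x$, where $\kappa:=1+i\gamma'$. Differentiating \eqref{eq:compat} $m-n-1$ times in $u$, and setting $u=0$, we get
$$
\Im\Big(\kappa^nw_1-in(\kappa^{n-1}w_2)'+\sum_{j=2}^nQ_jw_{j+1}\Big)=O(\rho^2),
$$
where $Q_j$ is a differential operator in $x$ of order at most $j$, with smooth coefficients. We integrate from $0$ to $x$, and use \eqref{eq:wj}. With $\ol\rho(x):=\max_{[0,x]}\rho$, the result is
\begin{equation}\label{eq:balance}
\big((m-1)!+o(1)\big)\int_0^x\eta\,+\,n(m-2)!\,q(x)\leq o\big(\ol\rho(x)^2\big)+\sum_{j=2}^n\int_0^x|Q_jw_{j+1}|.
\end{equation}
Since $\eta'(0)=0$, we have $\eta^2=2\int_0^x\eta\eta'=o(\int_0^x\eta)$. So the left hand side of \eqref{eq:balance} is at least a positive constant times $\rho(x)^2$.

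\textbf{(III)} We claim that the last sum in \eqref{eq:balance} is also $o(\ol\rho^{\,2})$. If $\rho^2$ has finite order $2a$ at $0$, then $a>1$, and $\rho$ is comparable to $x^a$. The smooth function $w_{j+1}$ has order at least $a(j+1)$. Hence
$$
\int_0^x|Q_jw_{j+1}|=O\big(x^{a(j+1)-j+1}\big)=O\big(x^{2a+(a-1)(j-1)}\big)=o(x^{2a}).
$$
If $\rho^2$ is flat, then so is $w_{j+1}$, which we may thus redefine to be zero on $(-\infty,0]$ without loss of smoothness. Recall the Landau--Kolmogorov inequality for the supremum norm on a half line: $\|w^{(j)}\|\leq C_k\|w\|^{1-j/k}\|w^{(k)}\|^{j/k}$ for $0\leq j\leq k$. On $(-\infty,x]$ we have $\|w_{j+1}\|=O(\ol\rho(x)^3)$. Taking $k=6n$, we obtain $Q_jw_{j+1}=O(\ol\rho(x)^{5/2})$ on $[0,x]$, which proves the claim.

Thus $\rho^2=o(\ol\rho^{\,2})$ as $x\to0+$. This is absurd, since there are arbitrarily small $x>0$ with $\rho(x)=\ol\rho(x)>0$.
\end{proof}

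\begin{proof}[Proof of the bound in Theorem \ref{thm:4}]
Since the zero of $W$ is isolated, no $\zeta_j(x)$ is real for small $x\neq0$. Let $N_\pm$ be the number of them in the upper half plane when $\pm x>0$. Following the argument of each factor $y-\zeta_j$ around a narrow rectangle, we find that $\ind(W)=N_+-N_-$. By Lemma \ref{lem:roots}, $N_+\geq1$. The same lemma, applied to $f(-x,-y)$, gives $N_-\leq m-1$. So $\ind(\db^nf)=N_--N_+\leq m-2$.
\end{proof}

To pass to surfaces we use the classical formula of Bonnet, see \cite[Sec.~1]{AU}. A positively curved surface is described locally by its support function $h$, on an open subset of the sphere $\Sph^2$. Its principal directions and radii of curvature are the eigendirections and eigenvalues of $\Hess_{\Sph^2}h+hI$. Conversely, every $h$ for which this operator is positive definite describes such a surface, which is an ovaloid if $h$ is defined on all of $\Sph^2$. In a stereographic coordinate $z$,
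\begin{equation}\label{eq:bonnet}
\Hess_{\Sph^2}h\,(\db,\db)=\frac{\db^2f}{1+|z|^2},\qquad f:=(1+|z|^2)h.
\end{equation}
So the umbilics are the zeros of $\db^2f$, and they have the same order and half the index. Adding a constant to $h$ does not change $\db^2f$. Hence every germ $\db^2f$ arises from a surface.

\begin{proof}[Proof of the bounds in Theorem \ref{thm:5}]
A M\"{o}bius transformation multiplies the trace-free second fundamental form by a nonvanishing function. So we may assume that the surface is positively curved at the umbilic. By \eqref{eq:bonnet} and Theorem \ref{thm:4}, the index is at most $m/2-1$ when $m\geq3$. When $m\leq2$, it is at most $1$ by Lemma \ref{lem:trivial}. A solitary umbilic on a closed convex surface has index $2$, and therefore has order at least $6$.
\end{proof}

\section{Sharp Examples}\label{sec:ex}

\subsection{}\label{sub:local}
Let $n\geq2$ and $m\geq3$. We construct a smooth function $f$, with Taylor series a nonzero multiple of $y^{m+n}$, such that $\db^nf$ has an isolated zero of index $m-2$ at $o$. This completes the proof of Theorem \ref{thm:4}, and by \eqref{eq:bonnet} that of the first statement in Theorem \ref{thm:5}. All of the turning will take place in a flat cusp around the $x$-axis.

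Take a real monic polynomial $P(Y)$ of degree $m$ with simple zeros, exactly $m-2$ of which are real. Fix $\beta>0$ so small that the equation $P(Y)=\beta\sin\tau$ has $m-2$ simple real roots $Y_j(\tau)$, and a root $\zeta(\tau)$ in the upper half plane, for all $\tau\in\R$. These are smooth periodic functions of $\tau$. The polynomial
$$
Q(\tau,Y):=\frac{P(Y)-P(\zeta(\tau))}{Y-\zeta(\tau)}=\sum_{k=0}^{m-1}\zeta(\tau)^kP_k(Y)
$$
vanishes at each $Y_j(\tau)$. Here $P_k$ has degree $m-1-k$, so $P'$ is a combination of the $P_k$. Further, the functions $\zeta(\tau)^k$ are linearly independent, since $\zeta$ is not constant. So there is a combination $w(\tau)$ of their conjugates such that the average of $wQ$ over a period is $P'$. Then $\psi:=P'-\Re(wQ)$ has average zero, and
\begin{equation}\label{eq:psi}
\psi\big(\tau,Y_j(\tau)\big)=P'\big(Y_j(\tau)\big)\neq0.
\end{equation}
Choose real polynomials $F_0(Y)$ and $F_1(\tau,Y)$ in $Y$, the latter with smooth periodic coefficients and of degree at most $m+n-2$, such that
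$$
\partial_Y^nF_0=P,\qquad \partial_\tau\partial_Y^{n-1}F_1=\psi.
$$

Now for $x>0$ set
$$
\delta:=e^{-1/x},\qquad \tau:=-x^{-2},\qquad Y:=y/\delta,\qquad \chi:=-\beta\,\delta^m(\tau')^{-2}\sin\tau,
$$
and for a small $\epsilon>0$ define
$$
f:=\delta^{m+n}\big(F_0(Y)+\epsilon F_1(\tau,Y)\big)+\frac{3n}{(n+1)!}\Big(\chi\,y^{n-2}+\frac{n-2}{6n}\,\chi''y^n\Big).
$$
This is the sum of $m!\,y^{m+n}/(m+n)!$ and a polynomial in $y$ whose coefficients are flat at $x=0$. So $f$ extends smoothly to $\R^2$ by the rule $f(-x,-y)=(-1)^{m+n}f(x,y)$. Then $W(-x,-y)=(-1)^mW(x,y)$, and $W(0,y)=y^m$.

We estimate $W$ as $x\to0+$, for $|y|\leq1$. Note that $\delta'/\delta$ and $\tau''/\tau'$ are $o(\tau')$, while $\delta(\tau')^k\to0$ for every $k$. Each $x$-derivative of the coefficients of $f$ costs a factor $O(\tau')$. In particular
$$
\chi''=\delta^m\big(\beta\sin\tau+o(1)\big),\qquad \chi^{(k+2)}=O\big(\delta^m(\tau')^k\big).
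$$
The constants in the second summand of $f$ were chosen so that its image under $(\partial_y+i\partial_x)^n$ is $-\chi''$ plus a combination of the terms $\chi^{(k+2)}y^k$ with $2\leq k\leq n$; the terms linear in $y$ cancel. Further, $\chi^{(k+2)}y^k$, and the image of the first summand of $f$ under $\partial_x^k\partial_y^{n-k}$ for $k\geq1$, are both
$$
O\big(\delta^m(\delta\tau')^k(1+|Y|)^{m-1+k}\big).
$$
Since $\delta(1+|Y|)\leq2$, it follows that
\begin{align*}
\delta^{-m}\Re W&=P(Y)-\beta\sin\tau+\epsilon\,\partial_Y^nF_1(\tau,Y)+o\big((1+|Y|)^m\big),\\
\delta^{-m-1}(\tau')^{-1}\Im W&=n\epsilon\,\psi(\tau,Y)+o(1),
\end{align*}
where the first estimate is uniform for $|y|\leq1$, and the second is uniform for bounded $Y$.

By \eqref{eq:psi}, there are disjoint closed intervals $I_j(\tau)$ of fixed length, centered at $Y_j(\tau)$, on which $\psi(\tau,\cdot)$ has the sign of $P'(Y_j(\tau))$. Outside their interiors, $|P(Y)-\beta\sin\tau|$ exceeds a positive constant times $(1+|Y|)^m$. Fix $\epsilon$ sufficiently small. Then, for all small $x>0$, $\Re W$ has the sign of $P(Y)-\beta\sin\tau$ outside these interiors, and $\Im W$ has the sign of $P'(Y_j)$ on $I_j$. In particular, the zero of $W$ at $o$ is isolated. Further, as $Y$ increases through $I_j$, $W$ passes either from the left half plane to the right one above the origin, or from the right half plane to the left one below it. Both motions are clockwise. So along the right half of a narrow rectangle, from $(0,-1)$ to $(0,1)$, the argument of $W$ decreases by $(m-2)\pi$. By symmetry the left half contributes the same amount. Thus $\ind(\db^nf)=-\ind(W)=m-2$.

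\subsection{}
It remains to construct the closed surface in Theorem \ref{thm:5}. We use the doubly periodic function of Ando and Umehara \cite{AU},
$$
F:=a(x)-a(y)+\sin x\sin y,\qquad a(t):=\sin^4t+3\sin^2t,
$$
which satisfies
$$
4\,\db^2F=12-16(\sin^4x+\sin^4y)+2i\cos x\cos y.
$$
The range $\Omega$ of $\db^2F$ is compact and misses the ray $[0,\infty)$. So it misses a closed sector $\Sigma$ of positive angle, with vertex $0$, which is bisected by this ray.

By Section \ref{sub:local}, with $n=2$ and $m=6$, there is a smooth function $h$ on $\Sph^2$ whose trace-free Hessian has an isolated zero of order $6$ at a point $p$, where its eigendirections have index $2$. Take a stereographic coordinate $z$ with $p$ at infinity, and let $f:=(1+|z|^2)h$. For large $R$, $\db^2f$ has no zeros in $|z|\geq R$. By the Poincar\'{e}--Hopf theorem, its winding number along $|z|=R$ is zero. So $-\db^2f$ has a continuous argument on this circle, which we may approximate uniformly by $-2\Im g$ for a polynomial $g(z)$. Let $w$ be an entire function with $w'=e^g$. If the approximation is close enough, then
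$$
-\db^2f\big/\,\ol{w'}^{\,2}\in\Sigma\smallsetminus\{0\}
$$
on some annulus $R'\leq|z|\leq R$. Let $A\geq0$ be a smooth function which vanishes for $|z|\geq R$, and equals a sufficiently large constant for $|z|\leq R'$. Then
$$
\db^2f+A\,\ol{w'}^{\,2}\,c\neq0\qquad\text{for all }|z|\leq R\text{ and }c\in\Omega.
$$
Indeed, this holds on the annulus because $\Omega$ misses $\Sigma$, and on the inner disk because $A$ is large. Now set $f_\lambda:=f+\lambda^{-2}A\,F(\lambda w)$. As $\lambda\to\infty$,
$$
\db^2f_\lambda=\db^2f+A\,\ol{w'}^{\,2}\,(\db^2F)(\lambda w)+O(1/\lambda).
$$
By compactness, $\db^2f_\lambda$ has no zeros in $|z|\leq R$ for large $\lambda$, while $f_\lambda=f$ elsewhere. Hence $f_\lambda/(1+|z|^2)$ extends to a smooth function on $\Sph^2$ which agrees with $h$ near $p$. After adding a large constant, it is the support function of a smooth ovaloid with exactly one umbilic, and this umbilic has order $6$.

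\end{document}
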